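\documentclass[oneside,leqno,10pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\A}{\mathcal A}
\newcommand{\Apol}{\mathcal A_{\mathrm{pol}}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Sg}{\mathfrak S}
\newcommand{\fD}{\mathfrak D}
\newcommand{\qi}{\mathbf i}
\newcommand{\qj}{\mathbf j}
\newcommand{\qk}{\mathbf k}
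\newcommand{\ee}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\age}{age}

\title{The Kodaira dimension of Siegel modular varieties\\ with arbitrary polarisation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}

Let $\Apol(n)$ be the moduli space of $g$-dimensional abelian varieties with a polarisation of any given type and a full level-$n$ structure. We prove that it is of general type if $g\geq2$, $n\geq4$, if $g\geq3$, $n\geq3$, if $g\geq4$, $n\geq2$, and for all $n\geq1$ if $g\geq7$. This range is the one known for principal polarisations, and it is optimal. We also prove that, among all genera $g\geq2$, all types and all levels, only finitely many of these spaces are not of general type.

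\section{Introduction}

Let $g\geq2$ and let $V:=\Q^{2g}$ carry the standard symplectic form $\la\,,\ra$. A lattice $L\subset V$ is \emph{integral} if it is contained in its dual $L^\vee$. It is then an orthogonal sum of planes
\begin{equation}\label{planes}
H_a=\Z u_a+\Z v_a,\qquad \la u_a,v_a\ra=e_a>0,\qquad e_1\mid e_2\mid\dots\mid e_g,
\end{equation}
and $(e_1,\dots,e_g)$ is its \emph{type}. The groups
\[
\Gamma_L:=\{\gamma\in\Sp(V)\mid\gamma L=L\}\quad\text{and}\quad
\Gamma_L(n):=\{\gamma\in\Gamma_L\mid(\gamma-1)L\subset nL\}
\]
act on the Siegel upper half space $\Sg_g$, which has dimension $D:=g(g+1)/2$. The quotients $\Apol$ and $\Apol(n)$ parametrise abelian varieties with a polarisation of this type, without and with a full level-$n$ structure. Proportional types give the same space, so we normalise $e_1=1$ when counting types. In the principal case we write $\A_g$ and $\A_g(n)$. The Kodaira dimension always refers to a smooth projective model.

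By work of Tai \cite{Tai82}, Freitag \cite{Fr} and Mumford \cite{Mu83}, $\A_g$ is of general type for $g\geq7$. More generally, $\A_g(n)$ is of general type for $n\geq n_0(g)$, where
\[
\begin{array}{c|cccccc}
g&2&3&4&5&6&\geq7\\\hline
n_0(g)&4&3&2&2&2&1
\end{array}
\]
(see \cite[\S II.2]{HS}). For $n<n_0(g)$ it is unirational, except for $\A_6$, which has Kodaira dimension $0$ by a recent preprint of Wang \cite{Wa}.

Less is known for other polarisations. Tai \cite{Tai95} proved that $\Apol$ is of general type for $g\geq16$, and for $g\geq8$ if all $e_a$ are odd and sums of two squares. Gritsenko treated the type $(1,\dots,1,2)$ for $g\geq13$; see \cite[\S II.2]{HS}. Horinaga and Maeda \cite{HM} have just settled $g=12$ for all types, and shown that the Kodaira dimension is non-negative for $g=11$ and $15$. With level structure, Hulek \cite{Hu} proved general type for $g=2$ and $n\geq4$ prime to $e_2$. For $g\geq3$, Schellhammer \cite{Sche} proved it when the quotients $e_{a+1}/e_a$ are pairwise coprime, $e_g\neq2$, and $n\geq3$ is prime to $e_g$ and exceeds a bound that grows with the polarisation.

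We show that no condition on the polarisation is needed.

\begin{thmA}
Let $g\geq2$ and $n\geq n_0(g)$. Then $\Apol(n)$ is of general type for every type of polarisation. In particular, $\Gamma\backslash\Sg_g$ is of general type for every $g\geq7$ and every arithmetic subgroup $\Gamma\subset\Sp(2g,\Q)$.
\end{thmA}

The principal case shows that $n_0(g)$ cannot be lowered (for $g=6$ this remark relies on \cite{Wa}; none of our proofs do). Below this bound there are only finitely many exceptions.

\begin{thmB}
There are only finitely many triples consisting of a genus $g\geq2$, a type $(1,e_2,\dots,e_g)$ and a level $n\geq1$ for which $\Apol(n)$ is not of general type.
\end{thmB}

In fact we prove such a finiteness statement for the lattices acting on any fixed irreducible bounded symmetric domain of rank at least two (Theorem~\ref{finite}). The closest earlier results are those of Borisov \cite{Bo} for subgroups of $\Sp(4,\Z)$ and of Ma \cite{Ma} for orthogonal groups of signature $(2,m)$ with $m\geq21$ or $m=17$. We do not determine the list of exceptions.

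For Theorem~A we need a modular form that vanishes to high order on all of the boundary. For non-principal polarisations the corank-1 components do not control the others, as Schellhammer's counterexample to the Barnes--Cohn inequality shows \cite[\S2]{Sche}. We map $\Apol$ to $\A_{4g}$ by Zarhin's trick \cite{Za} and pull back theta constants. The idea of pulling back Hermitian or quaternionic theta series is due to Tai \cite{Tai95}. What we add is a choice of characteristics for which a congruence modulo $4$ bounds the vanishing order in every corank. This settles all cases except $g=7$, $n=1$. There we need a second form, which only has to behave well in corank~1. Depending on the type, it comes from Mumford's form by the symmetrisation of \cite{Hu,Sche}, from a version of the dimension count of \cite{Tai82}, or from a cancellation in the theta series.

Theorem~B combines the Benjamini--Schramm convergence proved in \cite{ABB} with the Diskant inequality of \cite{BFJ}. The link between them is the convergence of Bergman kernels, an idea which for towers of coverings goes back to Kazhdan; see \cite{Ye}.

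We write $\ee(x):=\exp(2\pi ix)$, and $M_k(\Gamma)$ for the space of modular forms of weight $k$.

\section{Orders of vanishing at the boundary}

\subsection{Degenerations}

Instead of choosing a toroidal compactification, we consider all rational rays in the boundary cones at once.

\begin{defi}
A \emph{degeneration} is an element $N\neq0$ of the Lie algebra $\mathfrak{sp}(V)$ such that $N^2=0$ and the symmetric form $\la Nx,y\ra$ is positive semi-definite. It is \emph{integral} if $NL\subset L$. In a suitable rational symplectic basis $N=\bigl(\begin{smallmatrix}0&B\\0&0\end{smallmatrix}\bigr)$ with $B\geq0$, so that $\exp(zN)\tau=\tau+zB$. Let $F\neq0$ be a modular form of weight $k>0$ for some arithmetic group, with Fourier expansion $\sum_{S\geq0}a(S)\ee(\tr S\tau)$ in this basis. Define
\[
\ord_NF:=\min\{\tr(SB)\mid a(S)\neq0\}\quad\text{and}\quad\nu_N(F):=\frac{\ord_NF}{k}.
\]
\end{defi}

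For general $\tau$, the Petersson norm of $F$ at $\exp(iyN)\tau$ is $\exp(-2\pi y\ord_NF+o(y))$ as $y\to\infty$. So the definition does not depend on the basis. We have $\nu_N\geq0$ and $\nu_{cN}=c\nu_N$ for $c>0$. Given forms $F,G$ and a rational $t\in(0,1)$, a suitable product of powers satisfies
\begin{equation}\label{mix}
\nu_N(F^aG^b)=(1-t)\nu_N(F)+t\,\nu_N(G)\quad\text{for all }N.
\end{equation}
The degenerations of rank 1 are the positive rational multiples of the maps $N_v:x\mapsto\la v,x\ra v$. If $L$ is unimodular and $v\in L$ is primitive, $\ord_{N_v}$ is the usual order of vanishing on the boundary of $\A_g$.

\subsection{Extension of pluricanonical forms}

The next statement is a version of Tai's criterion \cite{Tai82}. We prove it because we need it for all $L$. The proof reduces the singularities on the boundary to those in the interior; a comparison of this kind also appears in \cite{HM}.

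\begin{prop}\label{criterion}
Assume that $n\geq3$, or that $n=2$ and $g\geq3$, or that $g\geq7$. Suppose there are a modular form $F\neq0$ for $\Gamma_L$ and a constant $c>1/(n(g+1))$ with $\nu_N(F)\geq c$ for all integral degenerations $N$. Then $\Gamma_L(n)\backslash\Sg_g$ is of general type.
\end{prop}

\begin{proof}
Let $Y$ be a smooth projective model, and $d\tau:=\bigwedge_{a\leq b}d\tau_{ab}$. Let $f\in M_{l(g+1)}(\Gamma_L)$ satisfy $\ord_{nN}f\geq l$ for all integral $N$. We claim that $\eta:=f\,(d\tau)^{\otimes l}$ is holomorphic on $Y$.

The claim implies the proposition. Choose a rational $\vartheta$ with $1/(cn(g+1))\leq\vartheta<1$. For $l$ sufficiently divisible we can take $f=F^aG$, where $F^a$ has weight $\vartheta l(g+1)$ and $G$ is any form of weight $(1-\vartheta)l(g+1)$. The dimension of the space of such $G$ grows like $l^D$.

To prove the claim, let $U\subset Y$ be a Zariski open set that is identified with part of the quotient over which $\Sg_g$ is unramified. It suffices to extend $\eta$ over a general point of each prime divisor in $Y\setminus U$. Take coordinates $(t,w)$ centred there, with the divisor given by $t=0$, and put $t=\ee(z)$. The inclusion lifts to a map $\phi(z,w)$ with values in $\Sg_g$, and $\phi(z+1,w)=T\phi(z,w)$ for some $T\in\Gamma_L(n)$.

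By the monodromy theorem, $T=T_s(1+N)$, where $T_s\in\Sp(V)$ has finite order $o$ and commutes with $N$, and $N^2=0$. By the nilpotent orbit theorem \cite[(4.12)]{Schm}, for large $y_0$ the map
\[
\Psi:=\exp\bigl((iy_0-z)N\bigr)\phi
\]
is holomorphic in $(t^{1/o},w)$ near the origin, $\tau_0:=\Psi(0,0)$ lies in $\Sg_g$, and $N$ is zero or a degeneration. In a basis adapted to $N$ we thus have $\phi=\Psi+(z-iy_0)B$. Hence
\begin{equation}\label{fbound}
f\circ\phi=O(|t|^{\ord_Nf}),
\end{equation}
where we put $\ord_0f:=0$.

The substitution $z\mapsto z+1$ changes $\Psi$ into $T_s\Psi$, so $T_s$ fixes $\tau_0$. Choose coordinates $x_1,\dots,x_D$ at $\tau_0$ with $x_j\circ T_s=\ee(a_j)x_j$ and $0\leq a_j<1$, and put $\age(T_s):=\sum a_j$. The constant vector field $B=\sum\xi_j\,\partial/\partial x_j$ is $T_s$-invariant, so $\xi_j\circ T_s=\ee(a_j)\xi_j$. Therefore $x_j\circ\Psi$ and $\xi_j\circ\Psi$ are both of the form $t^{a_j}$ times a holomorphic function of $(t,w)$. Since $d\phi=d\Psi+B\,dz$ and $d\tau$ is translation invariant,
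\begin{equation}\label{vbound}
\phi^*d\tau=(\text{unit})\cdot\bigwedge_j\bigl(d(x_j\circ\Psi)+(\xi_j\circ\Psi)\,dz\bigr)
=O\bigl(|t|^{\age(T_s)}\bigr)\,\frac{dt}{t}\wedge dw.
\end{equation}
By \eqref{fbound} and \eqref{vbound}, $\eta$ extends if $l\age(T_s)+\ord_Nf\geq l$.

For each eigenvalue $\zeta$ of $T$, the number $(\zeta-1)/n$ is an algebraic integer. So $T_s=1$ if $n\geq3$, and $T_s^2=1$ if $n=2$. If $T_s\neq\pm1$, Lemma~\ref{agelemma} now gives $\age(T_s)\geq1$. If $T_s=\pm1$, then $1+N\in\Gamma_L(n)$, because $-1\in\Gamma_L(n)$ for $n\leq2$. In that case either $N/n$ is an integral degeneration and $\ord_Nf\geq l$, or $N=0$ and $\phi$ is itself holomorphic in $(t,w)$. In every case $\eta$ extends.
\end{proof}

\subsection{Reduced lattices}

Suppose that the exponent $d=e_g$ of $L^\vee/L$ is square-free, and write
\[
L^\vee/L\cong\prod_{p\mid d}\F_p^{2r_p}.
\]
For $e\mid d$ let $L^{(e)}$ be the lattice $L\cap eL^\vee$ with the form $e^{-1}\la\,,\ra$. At a prime $p\mid e$ it equals $pL^\vee$ and its dual equals $L$. So $L^{(e)}$ is integral, it has the same isometry group as $L$, and $r_p$ is replaced by $g-r_p$ for $p\mid e$.

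\begin{defi}
An integral lattice $L$ is \emph{reduced} if $d$ is square-free and $r_p\leq g/2$ for all $p\mid d$.
\end{defi}

By Lemma~\ref{reduction} it will be enough to treat reduced lattices. \emph{From here to the end of Section~4 we assume that $L$ is reduced.}

\begin{lemma}\label{rankone}
Every integral degeneration of rank 1 is a positive integer multiple of $e^{-1}N_v$, where $v\in L$ is primitive and $\la v,L\ra=e\Z$. Here $e\mid d$, and $L^{(e)}=H\perp L'$ for a unimodular plane $H$ with first basis vector $v$. The vectors $v$ with a given $e$ form at most one $\Gamma_L$-orbit.
\end{lemma}

\begin{proof}
The map $cN_v$ preserves $L$ if and only if $ce\in\Z$. From $v/e\in L^\vee$ we get $dv/e\in L$, so $e\mid d$. Since $\la v,L^\vee\ra=\Z$, checking at each prime gives $e^{-1}\la v,L^{(e)}\ra=\Z$, and a unimodular plane splits off. The isometry class of $L'$ is determined by its elementary divisors, which depend only on $L$ and $e$.
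\end{proof}

\section{How to get from $\A_{4g}$ to $\Apol$}

\subsection{The quaternionic lattice and its theta constants}

Let $\HH$ be the rational Hamilton quaternions, with inner product $(x,y):=\operatorname{Re}(x\bar y)$, and let $\cO:=\Z+\Z\qi+\Z\qj+\Z\qk$. Choose $\alpha\in\cO$ with $(\alpha,\alpha)=d$. If $d$ is even, exactly two coordinates of $\alpha$ are odd, and we arrange that $\alpha\equiv1+\qi\bmod2\cO$. Give $V\otimes\HH$ the symplectic form $\la\,,\ra\otimes(\,,)$, again written $\la\,,\ra$, and put
\[
\Lambda:=L\otimes\cO+L^\vee\otimes\cO\alpha.
\]
This lattice is preserved by $\Gamma_L$ and by every integral degeneration. Both commute with left multiplication by $\cO$.

\begin{lemma}
There are $\alpha_1,\dots,\alpha_g\in\cO$ with $(\alpha_a,\alpha_a)=e_a$ such that $\Lambda$ is the orthogonal sum of the $4g$ unimodular planes
\[
P_{a,\eps}:=H_a\otimes e_a^{-1}\eps\alpha_a,\qquad1\leq a\leq g,\quad\eps\in\{1,\qi,\qj,\qk\}.
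\]
\end{lemma}

\begin{proof}
By \eqref{planes}, $\Lambda=\bigoplus_aH_a\otimes e_a^{-1}I_a$ with the left ideals $I_a:=e_a\cO+\cO\alpha$. Locally $I_a$ equals $\cO\alpha$ at the primes dividing $e_a$, and $\cO$ at the others. So $I_a$ is an integral unimodular lattice for $e_a^{-1}(\,,)$. Being positive definite of rank 4, it has a vector $\alpha_a$ of length 1. The vectors $\eps\alpha_a$ are orthonormal and hence a basis.
\end{proof}

Use the real symplectic basis $u_a/\sqrt{e_a}$, $v_a/\sqrt{e_a}$ for the coordinates $\tau$, and put $\beta_a:=\alpha_a/\sqrt{e_a}$. The homomorphism $\Gamma_L\to\Sp(\Lambda)\cong\Sp(8g,\Z)$ then corresponds to the embedding
\[
\Sg_g\to\Sg_{4g},\qquad\tau\mapsto\bigl(\tau_{ab}\,(\eps\beta_a,\eps'\beta_b)\bigr)_{(a,\eps),(b,\eps')}.
\]
Pulling back along it multiplies weights by 4.

By a \emph{characteristic} on a symplectic $\F_2$-space we mean a quadratic form whose polar form is the symplectic form. It is even or odd according to its Arf invariant. Let $Q$ be a characteristic on $\Lambda/2\Lambda$, and let $m',m''\in\{0,1\}^{4g}$ list its values on the first and second basis vectors of the planes $P_{a,\eps}$. The corresponding theta constant pulls back to
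\begin{equation}\label{theta}
\theta_Q(\tau)=\sum_{y\in\Z^{4g}+m'/2}\ee\Bigl(\tfrac12\sum_{a,b}\tau_{ab}(x_a,x_b)+\tfrac12\,y\cdot m''\Bigr),
\qquad x_a:=\sum_\eps y_{a,\eps}\,\eps\beta_a.
\end{equation}
By the theta transformation formula \cite[Ch.~V]{Ig}, $\Gamma_L$ acting in weight 16 permutes the functions $\theta_Q^8$ as it permutes the $Q$. Call $Q$ \emph{split even} if it is even on every plane $P_{a,\eps}$. In this case $\theta_Q\neq0$, since for diagonal $\tau$ it is a product of even theta constants of genus~1.

Let $N$ be an integral degeneration with image $W$, and put $\Lambda_W:=\Lambda\cap(W\otimes\HH)$. This is a primitive isotropic $\cO$-sublattice, so the restriction $Q_W$ of $Q$ to it is linear. For $Q$ invariant under $\qj$ define
\[
\mu_N(Q):=\begin{cases}
0&\text{if }Q_W=0,\\
4&\text{if $Q_W\neq0$ and $Q_W$ is invariant under }\qi,\\
2&\text{otherwise.}
\end{cases}
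\]

\begin{lemma}\label{congruence}
If $Q$ is $\qj$-invariant and $\theta_Q\neq0$, then $\ord_N\theta_Q^8\geq\mu_N(Q)$.
\end{lemma}

\begin{proof}
The form $b(x,y):=\la Nx,y\ra$ is integral and positive definite on
\[
X:=\Lambda/(\Lambda\cap\Lambda_W^\perp)=\operatorname{Hom}(\Lambda_W,\Z),
\]
and $Q_W$ is a class in $X/2X$. Write the theta series in a symplectic basis of $\Lambda$ that extends a basis of $\Lambda_W$. This shows that $\ord_N\theta_Q$ is at least the minimum of $\frac18b(x,x)$ over the $x$ in the class $Q_W$.

The units $\qi,\qj,\qk$ are isometries of $b$ with square $-1$, so $x,\qi x,\qj x$ are pairwise orthogonal. Thus
\[
b(x-\qj x,x-\qj x)=2b(x,x)\quad\text{and}\quad b(x-\qi x,x-\qj x)=b(x,x).
\]
Since $x-\qj x\in2X$, the first equation shows that $b(x,x)$ is even. If also $x-\qi x\in2X$, the second shows that $4\mid b(x,x)$. Finally, $b(x,x)>0$ when $Q_W\neq0$.
\end{proof}

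Let $\cQ$ be a non-empty $\Gamma_L$-stable set of $\qj$-invariant characteristics with $\theta_Q\neq0$. Then $\Theta:=\prod_{Q\in\cQ}\theta_Q^8$ is a non-zero modular form of weight $16|\cQ|$ for $\Gamma_L$, and
\begin{equation}\label{mean}
\nu_N(\Theta)\geq\frac1{16\,|\cQ|}\sum_{Q\in\cQ}\mu_N(Q).
\end{equation}
The choice of $\cQ$ depends on the parity of $d$.

\subsection{Odd exponent}

\begin{prop}\label{odd}
If $d$ is odd, there is a modular form $\Theta\neq0$ for $\Gamma_L$ such that
\[
\nu_N(\Theta)\geq\frac{2^g-2^{g-\rho}}{4(2^g+1)}
\]
for every integral degeneration $N$ of rank $\rho$.
\end{prop}

\begin{proof}
Here $\Lambda/2\Lambda=(L/2L)\otimes\cO$ is the orthogonal sum of four copies of $L/2L$. Let $\cQ$ consist of the characteristics $Q=q\oplus q\oplus q\oplus q$, with $q$ an even characteristic on $L/2L$. They are invariant under $\qi$ and $\qj$. They form one orbit, because the transvections $1+N_v\in\Gamma_L$, $v\in L$, generate $\Sp(L/2L)$.

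We have $Q(x\otimes\beta)=(\beta,\beta)\,q(x)$ for $\beta\in\cO$, and all $e_a$ are odd. So if $q$ is even on every $H_a$, then $Q$ is split even. Hence $\theta_Q\neq0$ for all $Q\in\cQ$.

Now $\mu_N(Q)=4$ unless $q$ vanishes on the image of $W\cap L$ in $L/2L$, which is isotropic of dimension $\rho$. Of the $2^{g-1}(2^g+1)$ even $q$, exactly $2^\rho\cdot2^{g-\rho-1}(2^{g-\rho}+1)$ do so. The bound follows from \eqref{mean}.
\end{proof}

\subsection{Even exponent}

Let $d$ be even. Write $L=L_1\perp L_2$, where $L_1$ is the sum of the $H_a$ with $e_a$ odd and $L_2$ is the sum of the others. Both are non-zero. Over $\Z_2$ the ring $\cO$ is local and $\alpha=(1+\beta(1-\qi))(1+\qi)$ for some $\beta\in\cO$, so $\cO\alpha=\cO(1+\qi)$. Thus, over $\Z_2$,
\[
\Lambda=(L_1\otimes\cO)\perp\bigl(\tfrac12L_2\otimes\cO(1+\qi)\bigr).
\]
For $u\in L_1$ and $w\in L_2$ let $\tilde u$ and $\tilde w$ be the classes of $u\otimes1$ and $\frac12w\otimes(1+\qi)$ in $\Lambda/2\Lambda$. These classes form non-degenerate subspaces $E_1$ and $E_2$. With $E:=E_1\perp E_2$ we have
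\[
\Lambda/2\Lambda=E\perp\qi E\perp\qj E\perp\qk E.
\]
For $x=x_0+\qi x_1+\qj x_2+\qk x_3$ put $\bar x:=x_0+x_1+x_2+x_3\in E$. This identifies $E$ with $\Lambda/((1+\qi)\Lambda+(1+\qj)\Lambda)$, on which $\Gamma_L$ acts. The action preserves $E_1$ and $E_2$, since they are the images of $L\otimes\cO$ and $L^\vee\otimes\cO\alpha$.

The $\qj$-invariant characteristics are
\[
Q(x)=q(x_0)+q'(x_1)+q(x_2)+q'(x_3),
\]
where $q,q'$ are characteristics on $E$. Define $\delta=\delta(Q)\in E$ by $q+q'=\la\delta,\cdot\ra$. Equivalently,
\begin{equation}\label{delta}
Q(x)+Q(\qi x)=\la\delta,\bar x\ra.
\end{equation}
Call $\delta$ \emph{mixed} if its components in $E_1$ and $E_2$ are both non-zero. For $c\in E$ put $Q^c(x):=Q(x)+\la c,\bar x\ra$. As $c$ varies, $Q^c$ runs through the $\qj$-invariant characteristics with the same $\delta$. Define
\[
\cQ:=\{Q\mid Q\text{ is $\qj$-invariant, $\delta(Q)$ is mixed, }\theta_Q\neq0\}.
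\]
By \eqref{delta} this set is $\Gamma_L$-stable.

\begin{lemma}\label{orbit}
\textup{(i)} Every $\delta\in E$ belongs to a $\qj$-invariant split even characteristic.

\textup{(ii)} If $Q\in\cQ$ and $c\in\delta(Q)^\perp$, then $Q^c\in\cQ$.
\end{lemma}

\begin{proof}
(i) Choose even characteristics $q_a,q_a'$ on $H_a/2H_a$, with the form divided by $e_a$. Use $q_a$ on $P_{a,1}$ and $P_{a,\qj}$, and $q'_a$ on $P_{a,\qi}$ and $P_{a,\qk}$. The space $E$ is the direct sum of the images of the $P_{a,1}$, and on the $a$th summand the linear form \eqref{delta} is $q_a+q_a'$. This can be any of the four linear forms.

(ii) For $u\in L_1$ and $w\in L_2$, the map $T:x\mapsto x+\la u,x\ra w+\la w,x\ra u$ lies in $\Gamma_L$. Since $2=(1-\qi)(1+\qi)$, it acts on $\Lambda/2\Lambda$ by
\[
T(\eps x)=\begin{cases}
\eps x+\la\tilde u,x\ra\,\eps(1+\qi)\tilde w&\text{for }x\in E_1,\\
\eps x+\la\tilde w,x\ra\,\eps(1+\qi)\tilde u&\text{for }x\in E_2.
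\end{cases}
\]
The difference $Q\circ T-Q$ is linear. Evaluating it on these vectors with \eqref{delta} gives
\[
Q\circ T=Q^{c(\tilde u,\tilde w)},\qquad c(\tilde u,\tilde w):=\la\delta,\tilde w\ra\tilde u+\la\delta,\tilde u\ra\tilde w.
\]
It remains to see that these vectors span $\delta^\perp$. Let $c=c_1+c_2\in\delta^\perp$ with $c_t\in E_t$. If $\la\delta,c_1\ra=\la\delta,c_2\ra=1$, then $c=c(c_1,c_2)$. Otherwise both pairings vanish. As $\delta$ is mixed, we can choose $\tilde u,\tilde w$ with $\la\delta,\tilde u\ra=\la\delta,\tilde w\ra=1$, and then $c=c(c_1,\tilde w)+c(\tilde u,c_2)$.
\end{proof}

\begin{prop}\label{even}
If $d$ is even, the form $\Theta$ defined by $\cQ$ satisfies $\nu_N(\Theta)\geq\frac18$ for every integral degeneration $N$. If $g\geq3$ and $N$ has rank at least 2, then $\nu_N(\Theta)\geq\frac18+\frac1{16|\cQ|}$.
\end{prop}

\begin{proof}
Let $N$ have rank $\rho$, and let $\overline W\subset E$ be the image of $\Lambda_W$. Over $\Z_2$ we have
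\[
\Lambda=\bigl(L\otimes(\Z_2+\Z_2\qj)\bigr)\oplus\bigl(L^\vee\otimes(\Z_2+\Z_2\qj)(1+\qi)\bigr),
\qquad E_1=L/2L^\vee,\quad E_2=L^\vee/L.
\]
Hence $\overline W=\overline W_1\oplus\overline W_2$, where
\[
\overline W_1=(W\cap L)/(W\cap2L^\vee)\subset E_1,\qquad
\overline W_2=(W\cap L^\vee)/(W\cap L)\subset E_2.
\]
In particular $\overline W$ is isotropic of dimension $\rho$.

By Lemma~\ref{orbit}, $\cQ$ is a disjoint union of classes $\{Q^c\mid c\in\delta^\perp\}$, and every mixed $\delta$ occurs. We bound the mean of $\mu_N$ on one class.

If $\delta\notin\overline W^\perp$, then $\mu_N=2$ on the whole class, by \eqref{delta}. If $\delta\in\overline W^\perp$, then $\mu_N$ takes only the values $0$ and $4$. The $c\in\delta^\perp$ with $\mu_N(Q^c)=0$ form the empty set or a coset of $\delta^\perp\cap\overline W^\perp$. So the mean is at least
\[
4(1-2^{-h}),\qquad h:=\dim(\overline W+\F_2\delta)-1.
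\]
We always have $h\geq1$. This is clear for $\rho\geq2$. For $\rho=1$ the line $\overline W$ lies in $E_1$ or $E_2$, so it does not contain the mixed vector $\delta$. Thus every class has mean at least 2, and \eqref{mean} gives the first claim.

The orthogonal complement of $\overline W_t$ in $E_t$ is non-zero for $t=1,2$, so $\overline W^\perp$ contains a mixed $\delta$. If $\rho<g$, one of these complements is larger than $\overline W_t$, and we can take $\delta\notin\overline W$. Hence for $\rho\geq3$, and for $\rho=2<g$, some class has $h\geq2$ and mean at least 3. This gives the second claim.
\end{proof}

\begin{cor}\label{uniform}
For every reduced $L$ there is a modular form $\Theta\neq0$ for $\Gamma_L$ with $\nu_N(\Theta)\geq1/(8+2^{3-g})$ for all integral degenerations $N$.
\end{cor}

\section{The corank-1 boundary in genus 7}

For $g=7$ and $n=1$, Proposition~\ref{criterion} asks for a constant $c>\frac18$. The form $\Theta$ achieves this in rank at least 2. For rank 1 we give three constructions, which together cover all reduced lattices.

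\subsection{Symmetrising Mumford's form}

\begin{lemma}\label{mumford}
Let $g=7$ and $r_p=1$ for all $p\mid d$. Then there is a modular form $G\neq0$ for $\Gamma_L$ with $\nu_N(G)\geq\frac2{15}$ for all integral $N$ of rank 1.
\end{lemma}

\begin{proof}
By \cite[Theorem~2.10]{Mu83}, the locus of singular theta divisors gives a form $\chi$ for $\Sp(14,\Z)$ whose weight is at most $\frac{15}2$ times its order of vanishing. Each unimodular lattice $L_0\supset L$ carries a copy $\chi_{L_0}$ of $\chi$, which is modular for $\Gamma_{L_0}$. Their product $G$ is modular for $\Gamma_L$.

The lattices $L_0$ correspond to the choices of a line in each factor $\F_p^2$ of $L^\vee/L$. Let $N=e^{-1}N_v$ be as in Lemma~\ref{rankone}. Then $v=av_0$ with $v_0$ primitive in $L_0$, where $a$ is the product of those $p\mid e$ for which the chosen line is spanned by $v/p$. So $N=(a^2/e)N_{v_0}$. The mean of $a^2/e$ over all $L_0$ is
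\[
\prod_{p\mid e}\frac{p+p\cdot p^{-1}}{p+1}=1.\qedhere
\]
\end{proof}

\subsection{The types $(1^5,2^2)$ and $(1^4,2^3)$}

\begin{lemma}\label{two}
Let $d=2$ and $r_2\geq2$. Then there is $c>\frac18$ such that the form of Proposition~\ref{even} satisfies $\nu_N(\Theta)\geq c$ for all integral $N$ of rank 1.
\end{lemma}

\begin{proof}
Take $\alpha=1+\qi$, and $\alpha_a=1$ or $1+\qi$ according as $e_a=1$ or $2$. Then $E$ is the sum of the planes $P_{a,1}$ modulo 2. By Lemma~\ref{rankone} it suffices to treat the finitely many $N=e_a^{-1}N_{u_a}$. For each of them we find $Q\in\cQ$ with $\mu_N(Q)=0$ and $\ord_N\theta_Q>0$. This makes \eqref{mean} strict and proves the lemma.

Let $H_a\subset L_t$ and $\{t,t'\}=\{1,2\}$. Define $Q$ by the following pair $(q,q')$.
\begin{itemize}
\item On the $a$th plane, $q$ and $q'$ are the two characteristics that vanish on the first basis vector. Both are even.
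\item On each other plane of $E_t$, $q=q'$ is even.
\item On $E_{t'}$, $q$ and $q'$ are odd and distinct. This is possible because $\dim E_{t'}\geq4$.
\end{itemize}
Then $\delta$ is mixed and $\mu_N(Q)=0$. The Arf invariants of $q$ and $q'=q+\la\delta,\cdot\ra$ differ by $q(\delta)$, so $q(\delta)=0$. The same holds for a split even $Q_0$ with this $\delta$, which exists by Lemma~\ref{orbit}(i). Hence $Q=Q_0^{c_0}$ with $\la c_0,\delta\ra=0$, and $Q\in\cQ$ by Lemma~\ref{orbit}(ii).

We must show that the terms of \eqref{theta} with $x_a=0$ add up to zero. Let $\beta\in\{1,(1+\qi)/\sqrt2\}$ be the common value of $\beta_b$ for $H_b\subset L_{t'}$. Apply the reflection in $\beta^\perp$ to all the $x_b$. This preserves their inner products and the coordinates $y_{b,\qj}$, $y_{b,\qk}$.

For $H_b\subset L_t$ with $b\neq a$, it replaces $(y_{b,1},y_{b,\qi})$ by $\pm(y_{b,\qi},y_{b,1})$. Since $q=q'$ is even on this plane, neither the range of summation nor the factor $\ee(\frac12y\cdot m'')$ changes. For $H_b\subset L_{t'}$, it replaces $y_{b,1}$ by $-y_{b,1}$ and fixes $y_{b,\qi}$. Since $q$ is odd on $E_{t'}$, these changes together multiply $\ee(\frac12y\cdot m'')$ by $-1$. So the sum equals its own negative.
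\end{proof}

\subsection{Counting modular forms}

\begin{lemma}\label{count}
Let $g\geq3$ and $s>0$, and assume that
\[
\frac{(4\pi^2/s)^g}{2\,g!\,\zeta(2g)}\;\kappa(L)<1,\qquad\text{where}\quad
\kappa(L):=\prod_{p\mid d}\frac{p^{r_p}+p^{g-r_p}}{p^g+1}.
\]
Then there is a modular form $G\neq0$ for $\Gamma_L$ with $\nu_N(G)\geq1/s$ for all integral $N$ of rank 1.
\end{lemma}

\begin{proof}
Let $k$ tend to infinity through sufficiently divisible even integers. By proportionality \cite{Mu77}, $\dim M_k(\Gamma_L)\sim c(L)k^D$, with $c(L)$ proportional to the covolume of $\Gamma_L$. For a unimodular lattice the constant is (see \cite[\S2]{Tai82})
\[
c_g=2^{(g-1)(g-2)/2}\prod_{j=1}^g\frac{(j-1)!}{(2j)!}|B_{2j}|,
\qquad\text{so}\qquad
\frac{c_g}{c_{g-1}}=\frac{2^{g-1}(g-1)!\,\zeta(2g)}{(2\pi)^{2g}}.
\]
Let $L_0\supset L$ be unimodular. By Witt's theorem and strong approximation, the index of $\Gamma_L\cap\Gamma_{L_0}$ in $\Gamma_{L_0}$ is the product over $p$ of the number of isotropic $r_p$-spaces in $\F_p^{2g}$. Its index in $\Gamma_L$ is the product of the numbers of Lagrangians in $\F_p^{2r_p}$. These numbers are $\prod_{j=1}^{r_p}(p^{2(g-j+1)}-1)/(p^j-1)$ and $\prod_{j=1}^{r_p}(p^j+1)$. Therefore
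\begin{equation}\label{volume}
c(L)=c_g\prod_{p\mid d}\;\prod_{j=1}^{r_p}\frac{p^{2(g-j+1)}-1}{p^{2j}-1}.
\end{equation}
This formula needs only that $d$ is square-free.

For each $e\mid d$ take $v$ and $L^{(e)}=H\perp L'$ as in Lemma~\ref{rankone}. Put $r'_p:=g-r_p$ for $p\mid e$ and $r'_p:=r_p$ otherwise, so that $L'$ has Pfaffian $\Pf(L')=\prod_{p\mid d}p^{r'_p}$. The Fourier--Jacobi coefficients $\phi_m$ of $G\in M_k(\Gamma_L)$ at $v$ are Jacobi forms of weight $k$ and index $m$ for $\Gamma_{L'}\ltimes L'$. We need $\phi_m=0$ for all $m<k/s$. By Lemma~\ref{jacobi} this imposes at most
\[
(1+o(1))\,c(L')\Pf(L')\,\frac{2^{g-2}}{g\,s^g}\,k^D
\]
linear conditions. By \eqref{volume}, applied to $L'$ and $L^{(e)}$, the ratio of this number to $\dim M_k(\Gamma_L)$ tends to
\[
\frac{(4\pi^2/s)^g}{2\,g!\,\zeta(2g)}\prod_{p\mid d}\frac{p^{r'_p}\,(p^{2(g-r'_p)}-1)}{p^{2g}-1}.
\]
Since $p^r(p^{2(g-r)}-1)+p^{g-r}(p^{2r}-1)=(p^g-1)(p^r+p^{g-r})$, the sum of the last product over all $e\mid d$ is $\kappa(L)$. So for large $k$ the total number of conditions is less than $\dim M_k(\Gamma_L)$.
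\end{proof}

\begin{prop}\label{seven}
Let $g=7$. There are a modular form $G\neq0$ for $\Gamma_L$ and a constant $c>\frac18$ with $\nu_N(G)\geq c$ for all integral $N$ of rank 1. If $d\neq2$ we can take $c=\frac5{39}$.
\end{prop}

\begin{proof}
Note that $\frac2{15}>\frac5{39}>\frac18$. By Lemmata~\ref{mumford} and~\ref{two} we may assume that $d\neq2$ and that $r_p\in\{2,3\}$ for some $p$. Each factor of $\kappa(L)$ is at most 1, and at most $p^{-r_p}+p^{r_p-7}$. If $r_p\geq2$ for an odd $p$, then
\[
\kappa(L)\leq3^{-2}+3^{-5}<0.116.
\]
Otherwise $r_2\geq2$ and $d$ has an odd prime factor, so
\[
\kappa(L)\leq(2^{-2}+2^{-5})(3^{-1}+3^{-6})<0.095.
\]
For $s=\frac{39}5$ we have $(4\pi^2/s)^7/(2\cdot7!)<8.45$. As $8.45\cdot0.116<1$, Lemma~\ref{count} applies.
\end{proof}

\section{General type results}

\subsection{All polarisations}

\begin{proof}[Proof of Theorem A]
A finite cover of a variety of general type is of general type. Every arithmetic subgroup of $\Sp(V)$ preserves an integral lattice. So by Lemma~\ref{reduction} it suffices to treat $\Gamma_L(n)$ with $L$ reduced. The hypothesis of Proposition~\ref{criterion} on $(g,n)$ holds whenever $n\geq n_0(g)$.

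If $n\geq n_0(g)$ and $(g,n)\neq(7,1)$, then
\[
n(g+1)>8+2^{3-g}.
\]
Indeed, the left side is at least $12$ for $g=2,3$, at least $10$ for $4\leq g\leq7$, and at least $9$ for $g\geq8$. In these cases Corollary~\ref{uniform} supplies the required form.

Let $(g,n)=(7,1)$. Take $G$ from Proposition~\ref{seven} and form $F=\Theta^aG^b$ as in \eqref{mix}.

Suppose that $d$ is even. In rank 1, Proposition~\ref{even} gives $\nu_N(F)\geq\frac{1-t}8+tc>\frac18$. In higher rank it gives $\nu_N(F)\geq(1-t)(\frac18+\frac1{16|\cQ|})$, which exceeds $\frac18$ for small $t$.

Suppose that $d$ is odd, and take $t=\frac3{10}$. Proposition~\ref{odd} gives
\[
\nu_N(F)\geq\frac7{10}\cdot\frac{16}{129}+\frac3{10}\cdot\frac5{39}>0.1252
\]
in rank 1, and $\nu_N(F)\geq\frac7{10}\cdot\frac{24}{129}>0.13$ in higher rank.

In both cases Proposition~\ref{criterion} completes the proof.
\end{proof}

\begin{rem}
The table compares the smallest levels given in \cite[\S5]{Sche} with those of Theorem~A.
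\[
\begin{array}{c|c|c|c}
g&\text{type}&\text{\cite{Sche}}&\text{Theorem A}\\\hline
3&(1,2,6)&7&3\\
3&(1,9,90)&113&3\\
4&(1,1,1,19)&9&2\\
7&(1,\dots,1,19)&8&1
\end{array}
\]
\end{rem}

\subsection{Finiteness of the exceptions}

This subsection does not use the theta constants. Let $\fD\subset\C^D$ be an irreducible bounded symmetric domain of rank at least 2, for example $\Sg_g$ in its bounded realisation.

\begin{theorem}\label{finite}
Up to conjugacy, only finitely many lattices $\Gamma\subset\Aut(\fD)^0$ have a quotient $\Gamma\backslash\fD$ that is not of general type.
\end{theorem}

The lattices may have torsion and need not be cocompact. They are arithmetic by Margulis' theorem, so $X:=\Gamma\backslash\fD$ has a Baily--Borel compactification $X^*$. Let $j(\gamma,z)$ be the Jacobian determinant. Automorphic forms with factor $j^{-m}$ are said to have \emph{degree} $m$; on $\Sg_g$ this means weight $m(g+1)$. The forms of degree 1 define an ample $\Q$-divisor class $H$ on $X^*$. Let $K(z,w)$ be the Bergman kernel of $\fD$, and put $\omega:=\frac i{2\pi}\partial\bar\partial\log K(z,z)$. Then $H^D=\int_X\omega^D$ by \cite{Mu77}.

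Call $x\in\fD$ \emph{$R$-thick} if the ball of radius $R$ about $x$ is disjoint from all its translates by elements $\gamma\neq1$ of $\Gamma$. We use two known theorems.

\begin{itemize}
\item[(a)] \cite[Theorem~1.5]{ABB}. Fix $R$. Along any sequence of pairwise non-conjugate lattices in a centre-free simple Lie group of real rank at least 2, the proportion of the volume of the quotient taken by the $R$-thick points tends to 1.
\item[(b)] \cite[Theorem~F]{BFJ}. Let $a,b$ be nef and big classes on a projective variety of dimension $D$, and let $s$ be maximal such that $a-sb$ is pseudo-effective. Then
\[
(a^{D-1}b)^{\frac D{D-1}}-(a^D)(b^D)^{\frac1{D-1}}\geq
\Bigl((a^{D-1}b)^{\frac1{D-1}}-s\,(b^D)^{\frac1{D-1}}\Bigr)^D.
\]
\end{itemize}

Let $F_0,\dots,F_r$ be an orthonormal basis of the square-integrable forms of degree 2. With a suitable normalisation of the inner product, their reproducing kernel is a Poincar\'e series \cite{Go,Ea}:
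\[
K_\Gamma(z,w):=\sum_aF_a(z)\overline{F_a(w)}=\sum_{\gamma\in\Gamma}K(\gamma z,w)^2j(\gamma,z)^2.
\]
For each set $I$ of $D+1$ indices let
\[
J_I:=\det\bigl(F_a,\ \partial_1F_a,\ \dots,\ \partial_DF_a\bigr)_{a\in I}.
\]
This Wronskian is an automorphic form of degree $m:=2(D+1)+1$. Let $\psi$ be the rational map to projective space given by the $J_I$, and $\omega_{FS}$ the Fubini--Study form of the hyperplane class.

\begin{lemma}\label{thick}
For every $\epsilon>0$ there is an $R$, independent of $\Gamma$, such that $\psi$ is defined and $\psi^*\omega_{FS}\geq(1-\epsilon)m\,\omega$ at every $R$-thick point.
\end{lemma}

\begin{proof}
After conjugating $\Gamma$ we may assume that the point is $0$. The invariant norm of $K(z,w)^2$ is
\[
n(z,w):=\frac{|K(z,w)|^2}{K(z,z)K(w,w)}.
\]
Its integral over $z$ for the invariant measure $K(z,z)\,dz$ equals 1, by the reproducing property.

Let $R>2$, and let $z,w$ lie within distance 1 of $0$. The balls of radius 1 about the points $\gamma z$, $\gamma\neq1$, are disjoint and at distance at least $R-1$ from $w$. By the mean value inequality,
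\[
\sum_{\gamma\neq1}n(\gamma z,w)\leq C\int_{\operatorname{dist}(\zeta,w)\geq R-1}n(\zeta,w)K(\zeta,\zeta)\,d\zeta,
\]
where $C$ depends only on $\fD$. The right side is independent of $w$ and $\Gamma$ and tends to 0 as $R\to\infty$. So $K_\Gamma\to K^2$ near $(0,0)$, uniformly in $\Gamma$. These kernels are holomorphic in $(z,\bar w)$, so their derivatives converge as well.

Put $\beta(z):=K_\Gamma(z,z)$. The Cauchy--Binet formula gives
\[
\sum_I|J_I|^2=\beta^{D+1}\det(\partial_a\bar\partial_b\log\beta).
\]
By homogeneity, $\det(\partial_a\bar\partial_b\log K(z,z))$ is a positive constant times $K(z,z)$. Hence $\sum|J_I|^2$ converges near $0$, with all derivatives, to a positive constant times $K(z,z)^m$. Applying $\frac i{2\pi}\partial\bar\partial\log$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{finite}]
By (a) we may assume that $\psi$ is defined. Let $Y\to X^*$ be a projective resolution on which both $(F_0:\dots:F_r)$ and $\psi$ are morphisms. Let $A$ and $P$ be the respective pull-backs of the hyperplane class, and write $H$ also for its pull-back to $Y$. All three classes are nef. Write $a\leq b$ if $b-a$ is pseudo-effective.

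The $F_a$ have degree 2 and the $J_I$ have degree $m$, so $A\leq2H$ and $P\leq mH$. The $F_a$ correspond to holomorphic sections of $A$ with the same ratios. The Wronskians of these sections, taken in local coordinates on $Y$, are holomorphic sections of $K_Y+(D+1)A$ with the same ratios as the $J_I$. Therefore
\begin{equation}\label{wronski}
P\leq K_Y+(D+1)A\leq K_Y+(m-1)H.
\end{equation}

Fix $\epsilon>0$ with $\epsilon+\epsilon^{1/D}<1/m$, and put $a:=P/m$. The number $P^D$ is the integral of the non-negative form $(\psi^*\omega_{FS})^D$. By Lemma~\ref{thick} and (a), all but finitely many conjugacy classes therefore satisfy
\[
a^D\geq(1-\epsilon)H^D.
\]
Since $a\leq H$ and both are nef, $a^D\leq a^{D-1}H\leq H^D$. So $x:=(a^{D-1}H/H^D)^{1/(D-1)}$ lies in $[1-\epsilon,1]$. Inequality (b) with $b=H$ now reads
\[
(x-s)^D\leq x^D-a^D/H^D\leq\epsilon.
\]
Hence $s\geq1-\epsilon-\epsilon^{1/D}>1-1/m$. Together with \eqref{wronski} this gives $K_Y\geq(sm-m+1)H$ with a positive coefficient. Thus $K_Y$ is big.
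\end{proof}

\begin{proof}[Proof of Theorem B]
By Theorem~A we may fix $g\leq6$ and $n\leq3$. By Theorem~\ref{finite} it remains to show that only finitely many types give groups $\pm\Gamma_L(n)$ in one conjugacy class of $\Sp(2g,\R)$. Each of these groups spans $\End(V)$ over $\Q$. A conjugation between two of them therefore preserves $\End(V)$, and so is induced by a rational similitude. Similitudes preserve the normalised type of a lattice. Finally, by the Jordan--Zassenhaus theorem, a fixed arithmetic group preserves only finitely many lattices in $V$ up to scalars.
\end{proof}

\section{Appendix: Technical lemmata}

\begin{lemma}\label{reduction}
For every integral lattice $L$ there is a reduced lattice $\tilde L$ such that, after conjugation by a rational similitude with positive multiplier, $\Gamma_L(n)\subset\Gamma_{\tilde L}(n)$ for all $n$.
\end{lemma}

\begin{proof}
Let $\mathcal R$ be the ring of endomorphisms of $V$ that preserve both $L$ and $L^\vee$. It is closed under adjoints, so the dual of an $\mathcal R$-stable lattice is $\mathcal R$-stable. For $\gamma\in\Gamma_L(n)$, both $(\gamma-1)/n$ and its adjoint $(\gamma^{-1}-1)/n$ preserve $L$. Hence $\gamma\in1+n\mathcal R$, and $\Gamma_L(n)\subset\Gamma_M(n)$ for every $\mathcal R$-stable lattice $M$.

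Let $M\supset L$ be maximal among the integral $\mathcal R$-stable lattices. If $M^\vee/M$ had exponent $ap^2$, then $M+apM^\vee$ would be a larger one. So the exponent is square-free. Let $e$ be the product of the primes with $r_p>g/2$. Then $M^{(e)}$ is $\mathcal R$-stable and reduced. A similitude turns its form $e^{-1}\la\,,\ra$ back into the standard one.
\end{proof}

The next lemma is due to Tai \cite{Tai82} for $\Sp(2g,\Z)$. In the range we need there is a short proof.

\begin{lemma}\label{agelemma}
Let $T\in\Sp(V)$, $T\neq\pm1$, have finite order and fix $\tau_0\in\Sg_g$. If $g\geq7$, or if $T^2=1$ and $g\geq3$, then $\age(T)\geq1$ at $\tau_0$.
\end{lemma}

\begin{proof}
The eigenvalues of $T$ on $V$ can be written as $\ee(\pm t_1),\dots,\ee(\pm t_g)$ so that those on the cotangent space at $\tau_0$ are $\ee(t_a+t_b)$, $a\leq b$. If $\|\cdot\|$ is the distance to the nearest integer, then
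\[
\age(T)\geq\sum_{a\leq b}\|t_a+t_b\|.
\]
If $T^2=1$, this sum is $h(g-h)/2$ for some $0<h<g$, which is at least 1 for $g\geq3$.

Otherwise $T^2$ has an eigenvalue of order $o\geq2$. Being rational, it has all primitive $o$th roots of unity as eigenvalues. Suppose that $o\neq6$. Then one of them has non-positive real part, so $\|2t_a\|\geq\frac14$ for some $a$. As $g\geq7$, there are three disjoint pairs $\{b,c\}$ of indices different from $a$. Each satisfies
\[
\|t_a+t_b\|+\|t_a+t_c\|+\|t_b+t_c\|\geq\|2t_a\|.
\]
Together with the term $\|2t_a\|$ this gives $\age(T)\geq1$.

If $o=6$, then $T$ has eigenvalues of order 12, and we may assume $t_1=\pm\frac1{12}$ and $t_2=\pm\frac5{12}$. Then $\|t_1+t_b\|+\|t_2+t_b\|\geq\|t_1-t_2\|\geq\frac13$ for all $b\geq3$, so $\age(T)\geq(g-2)/3\geq1$.
\end{proof}

\begin{lemma}\label{jacobi}
Let $L'$ be an integral symplectic lattice of rank $2h\geq4$, and $D':=h(h+1)/2$. Let $k$ tend to infinity through sufficiently divisible even integers, so that $\dim M_k(\Gamma_{L'})\sim c(L')k^{D'}$. Then the space of Jacobi forms of weight $k$ and index $m\geq0$ for $\Gamma_{L'}\ltimes L'$ has dimension at most
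\[
(1+o(1))\,c(L')\,k^{D'}\cdot2^{h-1}\bigl(m^h\Pf(L')+1\bigr),
\]
where the term $o(1)$ does not depend on $m$.
\end{lemma}

\begin{proof}
Embed the Satake compactification of $\Gamma_{L'}\backslash\Sg_h$ by the forms of some weight $w$. Its degree is $\Delta=D'!\,w^{D'}c(L')$. A general linear projection to $\PP^{D'}$ is finite. The fibre over a general point $x$ consists of $\Delta$ interior points, represented by $\tau_1,\dots,\tau_\Delta\in\Sg_h$, and $\Sg_h\to\PP^{D'}$ is a local isomorphism at all points over $x$. Assume $w\mid k$.

Let $f$ be a modular form of weight $k$ for a subgroup of finite index in $\Gamma_{L'}$, and suppose it vanishes to order greater than $k/w$ at all points over $x$. Then $f=0$. Indeed, let $\Delta_1$ be the degree over $\PP^{D'}$ of the Satake compactification for this subgroup. The norm of $f$ is a homogeneous polynomial of degree $\Delta_1k/w$, and its multiplicity at $x$ exceeds its degree.

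Now let $\phi(\tau,z)$ be a Jacobi form that vanishes to order greater than $k/w$ along each $\{\tau_j\}\times\C^h$. It then does so over all $\Gamma_{L'}$-translates of the $\tau_j$. For $\lambda,\mu\in\Q^h$ the function $\ee(m\,{}^t\!\lambda\tau\lambda)\,\phi(\tau,\tau\lambda+\mu)$ is modular of weight $k$ for a subgroup of finite index, so it is zero. By density, $\phi=0$.

It remains to count these vanishing conditions, one order at a time. If $\phi$ vanishes to order at least $\ell$ along $\{\tau_j\}\times\C^h$, its Taylor coefficients of order $\ell$ in $\tau-\tau_j$ are theta functions in $z$, for $2m$ times the polarisation given by $L'$. They are even, because $-1\in\Gamma_{L'}$ and $k$ is even. For $m>0$ the space of all such theta functions has dimension $(2m)^h\Pf(L')$. By the holomorphic Lefschetz formula, $z\mapsto-z$ has trace at most $2^h$ on it. So the even part has dimension at most $2^{h-1}(m^h\Pf(L')+1)$, and this bound also holds for $m=0$. The number of Taylor coefficients involved is
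\[
\Delta\binom{k/w+D'}{D'}=(1+o(1))\,c(L')\,k^{D'}.\qedhere
\]
\end{proof}

\end{document}
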